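\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\F}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\CPb}{\overline{\mathbf{CP}}{}^2}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\Int}{int}

\begin{document}
\title{Corks, plugs and exotic aspherical $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is no universal cork for closed $4$-manifolds when the fundamental group is unrestricted. For $n\geq 3$, the Akbulut--Yasui cork $W_n$ changes the smooth structure of a closed aspherical $4$-manifold, and every sequence of cork twists with the same effect uses a cork whose Floer theoretic $U$-order is at least $\lceil n/2\rceil$. This bound is sharp. Hence no finite collection of corks and simply connected plugs accounts for all cork twists of closed $4$-manifolds, even if its members are used any number of times and with either orientation. The closed simply connected case remains open.
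\end{abstract}
\maketitle

\section{Introduction}

Let $(W_n,f_n)$, $n\geq 1$, be the corks of Akbulut and Yasui \cite{AY}, and let $W_{m,n}$ ($m\geq1$, $n\geq 2$) be their plugs. Each $W_n$ is a contractible Stein manifold, and $W_1$ is Akbulut's original cork \cite{A}. Akbulut and Yasui proved that the involution $f_n$ of $\partial W_n$ does not extend smoothly over $W_n$, and that regluing $W_n$ by $f_n$ changes the smooth structure of a blown up elliptic surface \cite[Theorems 2.5 and 3.4]{AY}. The general background is the following theorem.

\begin{theorem}[\cite{CFHS}, \cite{M}, \cite{AM}]
Two homeomorphic closed simply connected smooth $4$-manifolds differ by regluing a compact contractible Stein submanifold by an involution of its boundary.
\end{theorem}

Here the cork depends on the pair. Akbulut asked whether $W_1$ is \emph{universal}, that is, whether it works for every pair, and \cite{AY} asks whether the corks and plugs listed there suffice for all $4$-manifolds. Tange \cite{T} and Yasui \cite{Y} found families of smooth structures that cannot come from one fixed embedded submanifold. When the embedding may vary, the strongest results we know are due to Ladu \cite{L2}. He proved that no $W_n$ is universal for closed simply connected manifolds. His obstruction applies to corks whose Floer theoretic difference element vanishes for one of the two orientations. Using work of Morgan and Szab\'o \cite{MS}, he also proved that no cork is universal for simply connected manifolds \emph{with boundary}. He conjectured that the same holds for closed simply connected manifolds.

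In this paper we give an obstruction for \emph{closed} manifolds which applies to \emph{every} cork. Our manifolds have infinite fundamental groups, so we do not settle Ladu's conjecture.

By a \emph{twist} we mean cutting out a compact simply connected codimension zero submanifold with connected boundary, and regluing it by a diffeomorphism of the boundary. A twist is \emph{neutral} if this submanifold has zero intersection form. All cork twists are neutral. In Section~\ref{sec:order} we assign to each neutral twist a non-negative integer, its \emph{$U$-order}. It depends only on the abstract submanifold and the gluing map, and not on the embedding or the orientation.

\begin{theorem}\label{th:main}
Let $n\geq 3$ and $r\geq 1$. There are closed oriented aspherical smooth $4$-manifolds $Z^0,\dots,Z^r$ with the following properties.

$(1)$ $Z^{j+1}$ is obtained from $Z^j$ by regluing one copy of $W_n$ via $f_n$. In particular, the $Z^j$ are all homeomorphic.

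$(2)$ If $i\neq j$, then every finite sequence of twists which changes $Z^i$ into a manifold diffeomorphic to $Z^j$ contains a neutral twist of $U$-order at least $\lceil n/2\rceil$. In particular, $Z^i$ and $Z^j$ are not diffeomorphic.

\noindent The bound in $(2)$ is sharp, since $(W_n,f_n)$ has $U$-order exactly $\lceil n/2\rceil$.
\end{theorem}

\begin{corollary}\label{cor:universal}
Let $\mathcal{F}$ consist of finitely many corks, finitely many simply connected plugs, and all the plugs $W_{m,n}$. There is an exotic pair of closed aspherical $4$-manifolds which is related by a single twist along one of the corks $W_k$, but by no finite sequence of twists along members of $\mathcal{F}$, with any embeddings and orientations.
\end{corollary}

The proof builds on several earlier ideas. Bounding the effect of a twist by a power of $U$ goes back to Morgan and Szab\'o \cite{MS}, and was developed for the difference element by Ladu \cite{L1}. The number $\lceil n/2\rceil$ already appears in work of Dai, Hedden and Mallick \cite{DHM}, as a lower bound for torsion in an equivariant Floer homology of $\partial W_n$. The first exotic closed aspherical $4$-manifolds were constructed by Davis, Hayden, Huang, Ruberman and Sunukjian \cite{DHHRS}. They applied Davis' reflection group trick \cite{D} to examples of Hayden and Piccirillo \cite{HP}, and bounded genera by embedding compact parts of a covering space into one chamber. (See \cite{KLMM} for an application of the trick to diffeomorphisms.) We use their construction with a different chamber. The new point is a property of infinite covering spaces which survives all twists of small $U$-order, even though each twist lifts to infinitely many twists in unknown positions.

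The paper is organized as follows. In Section~\ref{sec:order} we define the $U$-order, and an invariant called depth which twists of small $U$-order cannot change. In Section~\ref{sec:examples} we compute both for $W_n$. In Section~\ref{sec:reflection} we review the reflection group trick and construct the $Z^j$. In Section~\ref{sec:cover} we prove Theorem~\ref{th:main}, and obtain knotted corks in aspherical manifolds. Section~\ref{sec:remarks} lists what is left open.

\section{Corks, plugs and $U$-orders}\label{sec:order}

Manifolds and embeddings are smooth. We use Heegaard Floer homology over $\F=\Z/2$, graded so that the generator $1$ of $HF^-(S^3)=\F[U]$ has degree $0$. An element is \emph{torsion} if some $U^k$ kills it, and the least such $k\geq0$ is its \emph{$U$-order}.

Let $N$ be a compact oriented simply connected $4$-manifold with connected boundary, and $\s$ a spin$^c$ structure on $N$. Let $\phi(N,\s)\in HF^-(\partial N)$ be the image of $1$ under the map induced by $N$ minus a ball (\cite{OS2}; see \cite{JTZ}, \cite{Ze} for naturality). We use the following standard facts. The third is shown in the proof of \cite[Theorem 9.6]{OS3}, and the others are in \cite{OS2}.

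\begin{enumerate}
\item[(F1)] Let $P\subset \Int N$ be another such manifold, and $E=N-\Int P$. If the map $H_2(\partial P)\to H_2(N)$ is zero, then $\s$ is determined by $\s|P$ and $\s|E$, and $\phi(N,\s)=F_{E,\s|E}(\phi(P,\s|P))$.
\item[(F2)] If $c_1(\s)|\partial N$ is torsion, then the degree of $\phi(N,\s)$ is
\[(c_1(\s)^2-2b_2(N)-3\sigma(N))/4.\]
\item[(F3)] If $b_2^+(N)=0$ and $\partial N$ is a homology sphere, then $\phi(N,\s)$ is not torsion.
\item[(F4)] If $\hat\s$ extends $\s$ over $N\#\CPb$ and $c_1(\hat\s)$ has value $i$ on the exceptional sphere, then $\phi(N\#\CPb,\hat\s)=U^{(i^2-1)/8}\phi(N,\s)$.
\end{enumerate}

Let $(P,\tau)$ be the submanifold and gluing map of a neutral twist. Orient $P$ and put $Y=\partial P$. Let $P_\tau$ denote $P$ with its boundary identified with $Y$ through $\tau$, oriented so that $\partial P_\tau=Y$. Since the intersection form is zero, $H_1(Y)\cong H^2(P)$ is free. So $Y$ has a unique torsion spin$^c$ structure $\mathfrak t_0$. Each of $P$ and $P_\tau$ has a unique spin$^c$ structure with $c_1=0$. These give elements $\phi(P),\phi(P_\tau)\in HF^-(Y,\mathfrak t_0)$ of the same degree.

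\begin{definition}
The \emph{difference element} of a neutral twist (cf.\ \cite{L1}) is
\[\Delta(P,\tau)=\phi(P)+\phi(P_\tau).\]
The \emph{$U$-order} of the twist is the least $k\geq 0$ such that $U^k$ kills each of the two elements $\Delta(P,\tau)$, $\Delta(-P,\tau)$ which is torsion.
\end{definition}

The $U$-order is finite, and a twist and its inverse have the same $U$-order. If $P$ is contractible, then both elements are torsion by (F3), because $HF^\infty(\pm Y)\cong\F[U,U^{-1}]$ has at most one non-zero element in each degree.

\begin{definition}
Let $\M$ be the class of compact oriented simply connected $4$-manifolds with intersection form $\langle -1\rangle$ whose boundary is a homology sphere. For $M\in\M$ and odd $i$, let $\s_i$ be the spin$^c$ structure whose first Chern class has value $i$ on a chosen generator of $H_2(M)$. Put
\[\phi_i(M)=\phi(M,\s_i),\qquad \delta(M)=\phi_1(M)+\phi_{-1}(M).\]
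By (F2) and (F3), $\delta(M)$ is torsion. We call its $U$-order the \emph{depth} $\dep(M)$.
\end{definition}

The depth does not depend on the generator, so it is a diffeomorphism invariant.

\begin{lemma}\label{lem:twist}
Let $M^*$ be obtained from $M\in\M$ by a neutral twist of $U$-order $k$ in the interior. Then $M^*\in\M$ and $U^k\delta(M)=U^k\delta(M^*)$. In particular, if $k<\dep(M)$, then $\dep(M^*)=\dep(M)$.
\end{lemma}

\begin{proof}
Write $M=P\cup_Y E$ and $M^*=P_\tau\cup_Y E$. Both fundamental groups are the quotient of $\pi_1(E)$ by the normal closure of the image of $\pi_1(Y)$. The Euler characteristics, signatures and boundaries also agree. Hence $M^*\in\M$.

The images of $H_2(P)$ in $H_2(M)$ and of $H_2(P_\tau)$ in $H_2(M^*)$ are isotropic, hence zero. So (F1) applies to both decompositions, and $c_1(\s_{\pm1})$ vanishes on $P$. Thus $\s_1|E$ and $\s_{-1}|E$ are distinct, and both restrict to $\mathfrak t_0$. Extend them over $P_\tau$ by the structure with $c_1=0$. We obtain two distinct structures on $M^*$ with $c_1^2=-1$, which must be its structures $\s_{\pm1}$. Therefore
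\[\delta(M)+\delta(M^*)=(F_{E,\s_1|E}+F_{E,\s_{-1}|E})(\Delta(P,\tau)).\]

It remains to check that $\Delta(P,\tau)$ is torsion, which we already know for corks. By (F1) and (F3), the elements $\phi(P)$ and $\phi(P_\tau)$ have non-zero images in $HF^\infty(Y,\mathfrak t_0)$. Since $H^1(P)=0$, the map $H^1(Y)\to H^2(P,Y)$ is injective. Hence the cobordism map of $P$ lifts to the Floer homology of $Y$ with totally twisted coefficients \cite{OS2}, and the same holds for $P_\tau$. The totally twisted group $\underline{HF}^\infty(Y,\mathfrak t_0)$ is $\F[U,U^{-1}]$ by \cite[Theorem 10.12]{OS1}. So its image in $HF^\infty(Y,\mathfrak t_0)$ has at most one non-zero element in each degree. Thus $\phi(P)$ and $\phi(P_\tau)$ agree in $HF^\infty$, and their sum is torsion.
\end{proof}

\begin{lemma}\label{lem:torus}
Let $M\in\M$. If a generator of $H_2(M)$ is represented by an embedded sphere, then $\phi_i(M)=\phi_{-i}(M)$ for all $i$, so $\dep(M)=0$. If it is represented by an embedded torus, then $\dep(M)\leq1$.
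\end{lemma}

\begin{proof}
The first claim follows from (F4). Let $T$ be a torus representing the generator. In $M\#\CPb$, tube $T$ to the exceptional sphere $e$ to get a torus $\Sigma$ of square $-2$. Let $c_1(\s)$ take the values $-1$ on $T$ and $-3$ on $e$. Then
\[\langle c_1(\s),[\Sigma]\rangle-[\Sigma]^2=-2=-2g(\Sigma).\]
Under this condition, and since $H_1(M)=0$, the adjunction relation \cite[Theorem 3.1 and the remarks after it]{OS4} states that
\[\phi(M\#\CPb,\s)=U\,\phi(M\#\CPb,\s-PD[\Sigma]).\]
The class $c_1(\s-PD[\Sigma])$ takes the values $1$ on $T$ and $-1$ on $e$. So (F4) turns this relation into $U\phi_{-1}(M)=U\phi_1(M)$.
\end{proof}

For a knot $K\subset S^3$, let $X_p(K)$ be $B^4$ with a $p$-framed $2$-handle attached along $K$, and let $S^3_p(K)$ be its boundary. Let $V_s=V_s(K)$ be the usual non-negative integers from knot Floer homology (\cite{R}, \cite{NW}). They satisfy $V_{s+1}\leq V_s$ and $V_{-s}=V_s+s$, and the correction term of $+1$-surgery is $d(S^3_1(K))=-2V_0$.

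\begin{lemma}\label{lem:trace}
The manifold $M=X_{-1}(K)$ has depth $V_0(K)$. Moreover, $U^{V_0(K)}$ kills $\phi_i(M)+\phi_{-i}(M)$ for every odd $i$.
\end{lemma}

\begin{proof}
We use the integer surgery formula (\cite[Theorem 1.1]{OS5}; see \cite{MO} for $HF^-$). It computes $HF^-(\partial M)$ as the homology of a mapping cone built from maps $v\colon A_s\to B_s$ and $h\colon A_s\to B_{s-1}$, $s\in\Z$. Here $H_*(B_s)$ is a free $\F[U]$-module on one generator $\beta_s$, and the inclusion of $B_s$ into the cone sends $\beta_s$ to $\phi_{2s+1}(M)$. The module $H_*(A_s)$ is the sum of $\F[U]$ and a torsion module. The maps $v_*$ and $h_*$ kill the torsion, and are multiplication by $U^{V_s}$ and $U^{V_{-s}}$ on the free part. So the relations among the $\phi_i(M)$ are generated by the elements
\[\rho_s=U^{V_s}\beta_s+U^{V_{-s}}\beta_{s-1}.\]
By (F2), $\beta_s$ has degree $-s(s+1)$. Thus only finitely many $\rho_s$ contribute in each degree, and completions play no role.

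The relation $\rho_0$ gives $U^{V_0}\delta(M)=0$. Conversely, if $U^k\delta(M)=0$, then $U^k(\beta_0+\beta_{-1})$ is a finite sum $\sum c_s\rho_s$. For the largest $s$ with $c_s\neq0$ the generator $\beta_s$ occurs in this sum, so $s\leq 0$. For the smallest such $s$ the generator $\beta_{s-1}$ occurs, so $s\geq0$. Hence the sum is $c_0\rho_0$, and $k\geq V_0$.

Finally, for $s\geq1$ we have $V_s\leq V_0$, so $\rho_{s}$ and $\rho_{-s}$ give
\[U^{V_0}\phi_{\pm(2s+1)}(M)=U^{V_0+s}\phi_{\pm(2s-1)}(M).\]
The last claim follows by induction on $s$.
\end{proof}

\section{Examples}\label{sec:examples}

Let $L=a\cup b$ be a link of two unknots with linking number $\pm1$, whose components are exchanged by an orientation preserving involution of $S^3$. Put a dot on $a$ and the framing $0$ on $b$ to get a contractible manifold $C$. Exchanging the dot and the $0$ gives a manifold $C'$ with the same boundary $Y$. The symmetry induces an involution $f$ of $Y$, and $C'=C_f$.

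The cork $(W_n,f_n)$ of \cite{AY} arises in this way from the two-bridge link $L_n$ with Conway notation $C(2n,1,2n+2)$. We use the following picture of $L_n$. Join two disks by $2n+2$ parallel twisted bands, as in the standard spanning surface of a pretzel link. Give each of the first $2n+1$ bands one half twist, and give the last band $2n+3$ half twists in the opposite sense. This surface is orientable. Its oriented boundary is $L_n$, since
\[(2n+1)-\frac1{2n+3}=2n+\cfrac{1}{1+\cfrac1{2n+2}}.\]
We choose the sense of twisting so that the first $2n+1$ crossings are positive and the other $2n+3$ are negative. (The other choice reverses the orientation of $W_n$, which does not affect Theorem~\ref{th:main}.) Every crossing involves both components, so the linking number is $-1$.

For any $L$ as above, let $\mu$ be a small meridian of $a$. Attach a $-1$-framed $2$-handle along $\mu$ to $C$ and to $C'$, and call the results $M(L)$ and $M'(L)$ (compare \cite[Lemma 2.8]{AY}). They belong to $\M$ and differ by the twist $(C,f)$. We write $M_n=M(L_n)$ and $M_n'=M'(L_n)$.

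\begin{theorem}\label{th:order}
For $n\geq1$, the cork $(W_n,f_n)$ has $U$-order $\lceil n/2\rceil$. Moreover, $\dep(M_n)=\lceil n/2\rceil$ and $\dep(M'_n)=0$.
\end{theorem}

In $C'$ the knot $\mu$ bounds the cocore of the $2$-handle, which induces the framing $0$. So $M'(L)$ contains a sphere of square $-1$, and has depth $0$. In $M(L)$ the new $2$-handle cancels the $1$-handle. Blowing down $\mu$ changes the surgery coefficient of $a$ from $0$ to $+1$, and blowing down $a$ then lowers the framing of $b$ by one. Hence
\[M(L)=X_{-1}(K(L)),\]
where $K(L)$ is the image of $b$ in $S^3_1(a)=S^3$. The mirror image $\overline L$ of $L$ describes $-C$. So Theorem~\ref{th:order} follows from Lemma~\ref{lem:trace} and the next two lemmas.

\begin{lemma}
The element $\Delta(C,f)$ has $U$-order $V_0(K(L))$.
\end{lemma}

\begin{proof}
Let $E$ be the cobordism from $Y$ to $Y_{-1}(\mu)$ given by the $2$-handle along $\mu$. By (F1) and Lemma~\ref{lem:torus}, for every odd $i$ we have
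\begin{equation}\label{eq:image}
(F_{E,\s_i}+F_{E,\s_{-i}})(\Delta(C,f))=\phi_i(M(L))+\phi_{-i}(M(L)).
\end{equation}
Taking $i=1$ and using Lemma~\ref{lem:trace}, we see that the $U$-order is at least $V_0(K(L))$.

For the other inequality we use the surgery exact triangle over $\F[[U]]$ (\cite{OS1}, \cite{MO}):
\[\mathbf{HF}^-(Y_0(\mu))\xrightarrow{\ G\ }\mathbf{HF}^-(Y)\xrightarrow{\ F\ }\mathbf{HF}^-(Y_{-1}(\mu)),\qquad F=\sum_i F_{E,\s_i}.\]
The $0$-framed meridian cancels $a$ in the surgery diagram, so $Y_0(\mu)=S^1\times S^2$. Its Floer homology is generated by the relative invariant $\theta$ of $S^1\times B^3$ and by $\gamma\cdot\theta$, where $\gamma$ generates $H_1(S^1\times S^2)$. The cobordism defining $G$ has $H_1=0$, so $G(\gamma\cdot\theta)=0$. Its union with $S^1\times B^3$ is contractible, so $G(\theta)$ is not torsion by (F3). Thus $\ker F$ is a free module, and $F$ is injective on torsion elements. By \eqref{eq:image} and Lemma~\ref{lem:trace}, $F$ kills the torsion element $U^{V_0(K(L))}\Delta(C,f)$. So this element is zero.
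\end{proof}

\begin{lemma}
$V_0(K(L_n))=\lceil n/2\rceil$ and $V_0(K(\overline L_n))\leq\lceil n/2\rceil$.
\end{lemma}

\begin{proof}
We begin with the upper bounds. Our diagram of $L_n$ has two twist regions, with $2n+1$ positive and $2n+3$ negative crossings. Along each region the two components pass over each other alternately. The signed number of crossings at which a given component is on top is the linking number $-1$. So one of the components is on top at exactly $n$ positive and $n+1$ negative crossings. Since $b$ has no self-crossings, it bounds a disk, running either upwards or downwards from the diagram, which meets $a$ in $2n+1$ points. The same is true for $\overline L_n$.

Puncture the disk at these points, and join $n$ pairs of punctures of opposite signs by nested tubes along $a$. This gives an orientable surface of genus $n$ in the exterior of $a$, bounded by $b$ and one meridian of $a$. That meridian is unknotted in $S^3_1(a)$. Hence both $K(L_n)$ and $K(\overline L_n)$ have slice genus $g_4\leq n$. Rasmussen's inequality $V_0\leq\lceil g_4/2\rceil$ \cite{R} gives the upper bounds.

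For the lower bound, attach $2$-handles to $B^4$ along $a$ and $b$ with framings $1$ and $2$, and call the result $N$. Blowing down $a$ shows that $\partial N=S^3_1(K(L_n))$. The intersection form of $N$ is
\[\begin{pmatrix}1&-1\\-1&2\end{pmatrix},\]
which is positive definite. Cutting the last band of the spanning surface is an oriented band move from $L_n$ to the positive torus knot $T_{2,2n+1}$. Slide $b$ over $a$ according to this band move. The new attaching circle is $T_{2,2n+1}$, with framing $1+2-2=1$. So $N$ contains $X_1(T_{2,2n+1})$, and the complement is a positive definite $2$-handle cobordism between the homology spheres $S^3_1(T_{2,2n+1})$ and $S^3_1(K(L_n))$. By \cite[Theorem 9.6]{OS3} and \cite[Corollary 1.5]{OS6},
\[-2V_0(K(L_n))=d(S^3_1(K(L_n)))\leq d(S^3_1(T_{2,2n+1}))=-2\lceil n/2\rceil.\qedhere\]
\end{proof}

Theorem~\ref{th:order} and Lemma~\ref{lem:twist} already give explicit examples for Ladu's theorem on manifolds with boundary, and extend it from single twists to sequences.

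\begin{corollary}
Every sequence of cork twists changing $M_n$ into a manifold diffeomorphic to $M'_n$ uses a cork of $U$-order at least $\lceil n/2\rceil$. \qed
\end{corollary}

\section{The reflection group trick}\label{sec:reflection}

Fix $n$, and let $C=W_n$, $C'$ and $\mu$ be as in Section~\ref{sec:examples}. Let $S$ be a torus with an open disk removed. Attach $S\times D^2$ to $C$ by gluing $\partial S\times D^2$ to a neighborhood of $\mu$ with framing $-1$, and call the result $A$. Define $A'$ from $C'$ in the same way. Then $A$ and $A'$ have the same connected boundary, and differ by the twist $(W_n,f_n)$. Such genus one handles are used in \cite{HP} and \cite{DHHRS} to produce tori of square $0$. We use square $-1$ in order to apply Lemma~\ref{lem:torus}.

\begin{lemma}\label{lem:chamber}
$(1)$ $A$ and $A'$ are homotopy equivalent to $T^2$. The manifold $A'$ contains an embedded torus of square $-1$ whose inclusion is a homotopy equivalence.

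$(2)$ $A$ embeds in the interior of $M_n$.

$(3)$ The universal covers of $A$ and $A'$ are exhausted by compact contractible codimension zero submanifolds which embed in $B^4$.
\end{lemma}

\begin{proof}
(1) Collapsing the contractible piece gives a homotopy equivalence to $S/\partial S=T^2$. The torus in $A'$ is the union of $S\times0$ with the disk in $C'$ bounded by $\mu$.

(2) Add a trivial tube to the disk $D^2\times0$ in $D^2\times[-1,1]$. Thickening this surface gives an embedding of $S\times D^2$ in the $2$-handle $D^2\times D^2$ which respects the framed attaching circle. So $A$ embeds in $M_n$, and we push it into the interior.

(3) We first attach a $0$-framed $2$-handle $H$ along $\mu$. It cancels the $1$-handle of $C$ and leaves the $0$-framed unknot $b$, so $C\cup H=S^2\times D^2$ embeds in $S^4$. The manifold $C'\cup H$ embeds in the double of $C'$, because $\mu$ bounds a $0$-framed disk in $C'$. This double is $S^4$ by Mazur's argument \cite{Ma}. In both cases we may regard $S^4$ as the double of the ball $H$. Hence each of $C$ and $C'$ embeds in $D^2\times D^2$ so that the $0$-framed neighborhood of $\mu$ becomes $\partial D^2\times D^2$.

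The universal cover of $A$ is obtained from $\widetilde S\times D^2$, where $\widetilde S$ is a plane with a lattice of holes, by attaching a copy of $C$ at each hole with framing $-1$. Take a large disk in the plane whose boundary misses the holes, and let $S_0$ be its intersection with $\widetilde S$. Let $R$ be the union of $S_0\times D^2$ and the copies of $C$ attached to it. The manifolds $R$ are contractible and exhaust the cover.

Since $S_0$ has an outer boundary circle, there is a map $S_0\to SO(2)$ with any prescribed degrees on the inner boundary circles. Using it to change the trivialization of $S_0\times D^2$, we may assume that all the framings in $R$ are $0$. Now fill each hole with $D^2\times D^2$, and embed the corresponding copy of $C$ there as above. This embeds $R$ in a $4$-ball. The proof for $A'$ is the same.
\end{proof}

We now recall Davis' construction. By \cite{PS}, $\partial A$ has flag triangulations in which every cycle of length four has a diagonal, with arbitrarily many vertices. Fix one, with $v$ vertices. Let $\Gamma$ be the right-angled Coxeter group generated by the vertices, in which adjacent vertices commute. Glue copies of $A$ indexed by $\Gamma$, called \emph{chambers}, by reflecting in the $3$-cells dual to the vertices. This gives a smooth open $4$-manifold $D$ with a proper action of $\Gamma$. The commutator subgroup $\Gamma_0$ acts freely and preserves orientation. Put $Z=D/\Gamma_0$. The next theorem holds with any compact oriented $4$-manifold homotopy equivalent to $T^2$ in place of $A$.

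\begin{theorem}[{\cite{D}, \cite[Section 3 and the proof of Lemma 5.3]{DHHRS}}]\label{th:davis}
\leavevmode

$(1)$ $Z$ is a closed oriented aspherical smooth $4$-manifold. It is a union of $2^v$ chambers, half of which are oriented as $A$.

$(2)$ The chambers of $D$ can be listed as $A_1,A_2,\dots$ so that $A_{m+1}$ meets $D_m=A_1\cup\dots\cup A_m$ in a $3$-ball in their boundaries. Thus $D_m\cong A_1\natural\cdots\natural A_m$, and $\pi_1(D)$ is the free product of the groups $\pi_1(A_i)\cong\Z^2$.

$(3)$ Every subgroup of $\pi_1(Z)$ isomorphic to $\Z^2$ lies in $\pi_1(D)$.
\end{theorem}

Part (2) is stated in \cite{DHHRS} in the PL category. This suffices for us, since PL homeomorphic smooth $4$-manifolds are diffeomorphic.

Call a subgroup of $\pi_1(Z)$ a \emph{maximal torus subgroup} if it is maximal among the subgroups isomorphic to $\Z^2$.

\begin{lemma}\label{lem:group}
Sending a chamber to its fundamental group gives a bijection from the chambers of $Z$ to the conjugacy classes of maximal torus subgroups of $\pi_1(Z)$.
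\end{lemma}

\begin{proof}
By Theorem~\ref{th:davis} and the Kurosh subgroup theorem, every subgroup isomorphic to $\Z^2$ lies in a $\pi_1(D)$-conjugate of a free factor $\pi_1(A_i)$. Distinct conjugates of free factors intersect trivially, and distinct factors are not conjugate in $\pi_1(D)$. So these conjugates are exactly the maximal torus subgroups, and their $\pi_1(D)$-conjugacy classes correspond to the chambers of $D$. Conjugation by $\pi_1(Z)$ permutes these classes in the same way as $\Gamma_0$ permutes the chambers.
\end{proof}

\begin{definition}\label{def:Z}
Given $r$, choose the triangulation so that $2^{v-1}\geq r$, and list $r$ chambers of $Z$ which are oriented as $A$. For $0\leq j\leq r$, let $Z^j$ be obtained from $Z$ by regluing $W_n$ via $f_n$ in the interior of each of the first $j$ listed chambers. These $j$ chambers become copies of $A'$, and we call them \emph{twisted}.
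\end{definition}

Since $f_n$ extends to a homeomorphism of $W_n$, there is a homeomorphism $Z^j\to Z$ which preserves the chambers. So $Z^j$ is aspherical, and Lemma~\ref{lem:group} holds for $Z^j$. The gluings of the chambers are unchanged, so Theorem~\ref{th:davis}(2) also holds for the corresponding cover of $Z^j$, with each $A_i$ now a copy of $\pm A$ or $\pm A'$.

\section{Corks, plugs and covering spaces}\label{sec:cover}

\begin{definition}
A $4$-manifold without boundary is \emph{$k$-deep} if every compact subset has an open neighborhood which embeds in some $M\in\M$ with $\dep(M)=k$. The manifold $M$ may depend on the subset, and the embedding need not preserve orientation.
\end{definition}

A class of square $\pm1$ in $M\in\M$ generates $H_2(M)$. So Lemma~\ref{lem:torus} gives the following.

\begin{lemma}\label{lem:notorus}
If $k\geq2$, a $k$-deep manifold contains no embedded torus of square $\pm1$. \qed
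\end{lemma}

\begin{lemma}\label{lem:deep}
Let $G\subset\pi_1(Z^j)$ be the fundamental group of an untwisted chamber. Then the cover of $Z^j$ corresponding to $G$ is $\lceil n/2\rceil$-deep.
\end{lemma}

\begin{proof}
We use the notation of Theorem~\ref{th:davis}(2) for $Z^j$. Then $G=\pi_1(A_i)$ for a chamber $A_i$ diffeomorphic to $A$. For $m\geq i$, let $\widehat D_m$ be the cover of $D_m$ corresponding to $G$. Since $\pi_1(D_m)$ injects in $\pi_1(D)$, these are submanifolds of the cover of $Z^j$, and their interiors exhaust it. So a given compact subset lies in the interior of some $\widehat D_m$.

Identify $D_m$ with $A_1\natural\cdots\natural A_m$, formed along disjoint balls. The group $G$ is the free factor coming from $A_i$. So the lifts of these balls cut $\widehat D_m$ into one copy of $A_i$ and copies of universal covers of chambers, joined in the pattern of a tree. The compact subset lies in the part corresponding to a finite subtree. By Lemma~\ref{lem:chamber}(3), it therefore lies in the interior of a boundary sum
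\[A\,\natural\,R_1\,\natural\cdots\natural\,R_q,\]
where each $R_p$ is contractible and embeds in $B^4$.

All the summands have connected boundary, so this boundary sum depends only on the oriented summands. Embed $A$ in $\Int M_n$ by Lemma~\ref{lem:chamber}(2). Embed the $R_p$, with the required orientations, in disjoint small balls outside $A$, and join them to $A$ by thickened arcs. This embeds the boundary sum in $M_n$, which has depth $\lceil n/2\rceil$ by Theorem~\ref{th:order}.
\end{proof}

Let $X^*$ be obtained from a closed connected $4$-manifold $X$ by a twist $(P,\tau)$. As in the proof of Lemma~\ref{lem:twist}, van Kampen's theorem identifies $\pi_1(X^*)$ with $\pi_1(X)$. So a subgroup $G$ determines covers $\widehat X$ and $\widehat X^*$. Since $P$ is simply connected, its preimage in $\widehat X$ is a locally finite disjoint union of copies of $P$, one for each sheet. Twisting all of them gives $\widehat X^*$.

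\begin{lemma}\label{lem:lift}
Suppose that $G\neq\pi_1(X)$ and that $\widehat X$ is $k$-deep. Then the twist $(P,\tau)$ is neutral. If its $U$-order is less than $k$, then $\widehat X^*$ is also $k$-deep.
\end{lemma}

\begin{proof}
Two disjoint lifts of $P$ embed together in some $M\in\M$. If the intersection form of $P$ were non-zero, each lift would carry a non-zero class of $H_2(M)\cong\Z$. Two such classes have non-zero intersection number, which is a contradiction. So the twist is neutral.

Let $Q^*\subset\widehat X^*$ be compact. It meets only finitely many lifts of $P_\tau$, and we enlarge it to contain these. Replacing them by the corresponding lifts of $P$ gives a compact set $Q\subset\widehat X$ which misses all other lifts. By local finiteness, $Q$ has an open neighborhood $O$ which also misses the other lifts. After shrinking $O$, we can embed it in some $M\in\M$ of depth $k$.

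Now twist $M$ along the finitely many copies of $P$ in $Q$, one at a time. By Lemma~\ref{lem:twist}, each step gives a member of $\M$ of depth $k$. The final manifold contains the result of twisting $O$, which is an open neighborhood of $Q^*$ in $\widehat X^*$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{th:main}$]
Take the manifolds of Definition~\ref{def:Z}. They satisfy (1), and the statement on sharpness follows from Theorem~\ref{th:order}.

To prove (2), put $k=\lceil n/2\rceil\geq2$. Suppose that there is a sequence of twists
\[Z^i=X_0,\ X_1,\ \dots,\ X_l\cong Z^j\qquad(l\geq0)\]
in which every neutral twist has $U$-order less than $k$. Reversing the sequence if necessary, we may assume $i<j$. Identify the groups $\pi_1(X_t)$ as above.

By Lemmas~\ref{lem:chamber}(1) and \ref{lem:group}, $Z^j$ contains $j$ embedded tori of square $-1$ whose fundamental groups are pairwise non-conjugate maximal torus subgroups. So $X_l$ contains $j$ such tori, of square $\pm1$. By Lemma~\ref{lem:group}, their subgroups of $\pi_1(X_l)=\pi_1(Z^i)$ correspond to $j$ different chambers of $Z^i$. Only $i$ chambers of $Z^i$ are twisted. Hence one of the tori, say $T$, has as its fundamental group the group $G$ of an untwisted chamber.

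Let $\widehat X_t$ be the cover of $X_t$ corresponding to the proper subgroup $G$. By Lemma~\ref{lem:deep}, $\widehat X_0$ is $k$-deep. By Lemma~\ref{lem:lift} and induction, so is $\widehat X_l$. But $T$ lifts to an embedded torus in $\widehat X_l$ with the same normal bundle. This contradicts Lemma~\ref{lem:notorus}.
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{cor:universal}$]
The plug $W_{m,n}$ is simply connected with intersection form $\langle-2n-mn^2\rangle$ (see \cite[Section 2]{AY}), so it is not neutral. Thus $\mathcal F$ has only finitely many neutral members. Choose $k\geq3$ so that $\lceil k/2\rceil$ exceeds their $U$-orders, and take the pair $Z^0,Z^1$ which Theorem~\ref{th:main} gives for $W_k$.
\end{proof}

We also obtain an aspherical version of the knotted corks of \cite[Theorem 6.3]{AY}.

\begin{corollary}[Knotted corks]
For each $n\geq3$ there is a closed aspherical $4$-manifold containing two disjoint, equally oriented copies of $W_n$, such that the manifold and the results of its two cork twists are pairwise non-diffeomorphic.
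\end{corollary}

\begin{proof}
Take $r=2$ and the manifold $Z^1$. Twisting the copy of $W_n$ in the first listed chamber gives $Z^0$, and twisting the copy in the second gives $Z^2$.
\end{proof}

\section{Further remarks}\label{sec:remarks}

\begin{remark}
The simply connected case of the universal cork problem seems to need a different invariant. For a closed manifold with $b_2^+>1$, the monopole analogue of the $U$-order bounds the dimensions of the Seiberg--Witten moduli spaces whose invariants a twist can change. Once the $U$-order is positive, this says nothing about manifolds of simple type, and a proof of the simple type conjecture has been announced \cite{ST}. Our argument avoids this difficulty because it uses no invariant of the closed manifold itself.
\end{remark}

Our construction uses a different topological manifold for each $n$. Also, since the $U$-orders of the $W_n$ are unbounded, it does not decide whether the infinite list of corks in \cite{AY} suffices. Kang \cite{K} constructed a cork whose twist survives one stabilization by $S^2\times S^2$, whereas the twists along the corks of \cite{AY} do not. This suggests a positive answer to the second question below.

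\begin{question}
Is there a single closed $4$-manifold whose cork twists cannot all be generated by finitely many corks?
\end{question}

\begin{question}
Is there a cork twist of a closed $4$-manifold which cannot be reproduced by any sequence of twists along the corks of \cite{AY}, with both orientations allowed?
\end{question}

\end{document}
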